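# Chemorepulsion with logistic growth: convergence to a single wave across the pulled-to-pushed transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the one-dimensional Keller–Segel system with logistic growth and a repulsive signal. For every strength and range of the repulsion, we prove that each nontrivial solution whose initial support is bounded on the right converges to a single translate of the slowest traveling wave. There is exactly one critical strength. Up to a convergent correction, the front is located at $2t-\frac32\log t$ below it, at $2t-\frac12\log t$ at it, and at $\sigma^*t$ with $\sigma^*>2$ above it. The initial datum need not be monotone or close to a wave.

## 1. Introduction

This paper determines the long-time behavior of a population that diffuses, grows, and moves away from a chemical that it secretes. For $t>0$ and $x\in\mathbb R$, the density $\rho$ and the bounded signal $S$ solve
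$$
\rho_t=\rho_{xx}+\chi(\rho S_x)_x+\rho(1-\rho),\qquad -dS_{xx}+S=\rho. \tag{1.1}
$$
Here $\chi\ge0$ is the strength of the repulsion and $\sqrt d>0$ is its range. Thus $S=K*\rho$, with $K(x)=e^{-|x|/\sqrt d}/(2\sqrt d)$. We assume that
$$
\rho_{\rm in}\in L^\infty(\mathbb R),\qquad \rho_{\rm in}\ge0,\qquad \rho_{\rm in}\not\equiv0,\qquad \rho_{\rm in}=0\ \text{ on some half-line }[x_{\rm in},\infty). \tag{1.2}
$$
A *wave* of speed $\sigma$ is a positive solution $\varphi(x-\sigma t)$ with $\varphi(-\infty)=1$ and $\varphi(+\infty)=0$.

For $\chi=0$, Bramson [6] proved convergence to the slowest wave in the frame $2t-\frac32\log t$. Scalar pushed fronts have no logarithmic delay [17]. The delay $\frac12\log t$ at the boundary between the two regimes was established for scalar local equations in [10, 1, 2]. These equations have a pointwise comparison principle, which (1.1) lacks.

For (1.1), Hamel and Henderson [12] bounded the propagation speed from above and below. Henderson [14] and Griette, Henderson and Turanova [11] showed that the minimal wave speed is $2$ for weak repulsion and is large for strong repulsion. For small $d$, Avery, Holzer and Scheel [3] located a pulled-to-pushed transition and proved marginal spectral stability of the fronts. They left open whether the dynamics selects these fronts. Shen [18] constructed monotone waves and proved uniqueness and weighted stability for sufficiently fast ones. Ibrahim and Yue [15] study the stability of critical fronts under weak nonlocal advection. We solve the selection problem for all $\chi$ and $d$ and all data (1.2), with the front position up to $o(1)$.

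A related work is Demircigil's analysis [7] of a Go-or-Grow model, which also has no comparison principle. There, speed selection is obtained from two devices. The first is to integrate the density against an increasing weight. The second is to describe the solution relative to a wave, which leads to the equation for the neutral fractions of [9]. We use the first device to bound the critical strength from below. Our main tool is the tail mass $\int_x^\infty\rho$, which we describe by its displacement from a wave. The neutral-fraction operator appears in the equation for this displacement and determines both the critical strength and the logarithmic delay.

Cumulative populations have been used before to recover a comparison principle, for instance in the rank-based Go-or-Grow model described in the introduction of [7]. In our case the integrated equation remains nonlocal, and comparison requires a monotone density.

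## Results and Strategies of Proof

Let $\sigma^*=\sigma^*(\chi,d)$ be the minimal wave speed. Let $\varphi^*$ be the wave of that speed with $\varphi^*(0)=\frac12$; it is unique by Proposition 3.4.

**Main Theorem.** *For every $d>0$ there is $\chi^*>0$, with $2-\frac d2\le\chi^*\le32+8\sqrt d$, such that $\sigma^*=2$ for $\chi\le\chi^*$ and $\sigma^*>2$ for $\chi>\chi^*$. Set*
$$
X(t)=\sigma^*t-r\log t,\qquad r=\begin{cases}3/2&\text{if }\chi<\chi^*,\\ 1/2&\text{if }\chi=\chi^*,\\ 0&\text{if }\chi>\chi^*.\end{cases}
$$
*For every initial datum satisfying (1.2), there is $x_\infty\in\mathbb R$ such that*
$$
\lim_{t\to\infty}\ \sup_{x\ge0}\big|\rho(t,x)-\varphi^*(x-X(t)-x_\infty)\big|=0. \tag{1.3}
$$
*For large $t$, there is a unique $\bar x(t)\ge0$ with $\rho(t,\bar x(t))=\frac12$, and*
$$
\bar x(t)=X(t)+x_\infty+o(1),\qquad \dot{\bar x}(t)\to\sigma^*. \tag{1.4}
$$

For compactly supported data, the left front is covered by reflection.

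In Section 2, we show that two tail masses remain ordered if the larger one has a nonincreasing density. Section 3 collects the properties of waves that we need. Its rigidity argument adapts the sliding method of [5].

In Section 4, we study deformations of a wave. At speed $2$, the invariant density of the neutral fractions grows like $z^{n-1}$, with $n=3$ for $\chi<\chi^*$ and $n=1$ for $\chi=\chi^*$. This effective dimension gives $r=n/2$.

In Section 5, we show that the upward variation of $\log\rho$ is a Lyapunov functional, up to exponentially small errors. The failure of comparison is therefore integrable in time. We conclude with barriers of the type used in [8, 17] when $\sigma^*>2$. When $\sigma^*=2$, we build barriers from radial solutions of the heat equation in $\mathbb R^n$. The idea of matching a wave to a diffusive tail comes from [16, 10, 4].

*Conventions.* We set $\kappa=\chi/d$ and $z_\pm=\max(\pm z,0)$. The positive constants $C,c,\gamma,\eta$ may change from line to line. We fix a smooth $\zeta:\mathbb R\to[0,1]$ that vanishes on $(-\infty,0]$, is positive on $(0,\infty)$, and equals $1$ on $[1,\infty)$.

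## 2. The Tail Mass

### 2.1. Elementary Estimates

The equation for $\rho$ can be written as
$$
\rho_t=\rho_{xx}+\chi S_x\rho_x+\kappa\rho(K*\rho-\rho)+\rho(1-\rho). \tag{2.1}
$$
Duhamel's formula and the maximum principle give a unique global solution, with $0<\rho\le1+Ce^{-t}$ and $\|\rho_x(t)\|_\infty\le C(1+t^{-1/2})$. All its derivatives are bounded for $t\ge1$. In the linear equation for $\rho_x$, the only nonlocal term is $\kappa\rho\,K*\rho_x$, whose kernel is nonnegative. Hence nonincreasing data remain nonincreasing.

We use [12, Theorem 1.2], with the drift $-\chi K'*\rho$. It states that every bounded, nonnegative, nonzero classical solution satisfies
$$
\liminf_{t\to\infty}\ \inf_{|x|<ct}\rho(t,x)>0\qquad\text{for every }c\in(0,2). \tag{2.2}
$$

**Lemma 2.1 (Relaxation).** *If a bounded nonnegative solution satisfies $\rho\ge\delta>0$ on $[t-R,t]\times[x-R,x+R]$, then $|\rho(t,x)-1|\le Ce^{-\gamma R}$. The constants depend only on $\delta,\chi,d$ and $\|\rho\|_\infty$.*

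*Proof.* The function $w=\rho-1$ solves $w_s=w_{yy}+\chi S_yw_y+\kappa\rho(K*w-w)-\rho w$. We have $K*\cosh(\gamma\,\cdot)=(1-d\gamma^2)^{-1}\cosh(\gamma\,\cdot)$. So, for small $\gamma$,
$$
\|w\|_\infty\big(e^{-\gamma(s-t+R)}+2e^{-\gamma R}\cosh\gamma(y-x)\big)
$$
is a supersolution of this linear equation in the cylinder. It dominates $|w|$ for $s=t-R$ and for $|y-x|\ge R$. The maximum principle gives the result. ∎

### 2.2. Comparison of Tail Masses

A function $M(t,x)$ is *admissible* if it is continuous, is of class $C^{1,2}$ after the initial time, and has the following properties locally uniformly in $t$:

- $M-x_-$, $M_x$ and $M_{xx}$ are bounded;
- $M$ and $M_x$ decay exponentially as $x\to+\infty$.

Its *density* is $\rho=-M_x$. Define
$$
\mathcal P[M]=M_t-M_{xx}-\kappa\rho\,(K*M-M)-M+\int_x^\infty\rho^2\,dy. \tag{2.3}
$$
Since $\kappa(K*M-M)=-\chi K'*\rho$, the density solves (1.1) if and only if $\mathcal P[M]=0$.

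Let $M_1,M_2$ be admissible, with $\int(\partial_x\rho_2)_+dx<\infty$. Set $W=M_2-M_1$ and $b=-\kappa(K*M_1-M_1)$. Convexity and integration by parts give
$$
\int_x^\infty(\rho_2^2-\rho_1^2)\le2\int_x^\infty\rho_2(\rho_2-\rho_1)=2\rho_2W+2\int_x^\infty W\,\partial_y\rho_2 .
$$
Therefore
$$
W_t-W_{xx}-bW_x\ge\kappa\rho_2(K*W-W)+(1-2\rho_2)W-2\int_x^\infty W\,\partial_y\rho_2+\mathcal P[M_2]-\mathcal P[M_1]. \tag{2.4}
$$

**Lemma 2.2 (Comparison).** *Let $M_1,M_2$ be admissible on $[t_0,t_1]$. Suppose that $\rho_2\ge0$ and $\int(\partial_x\rho_2)_+dx\le\varepsilon(t)$, with $\varepsilon$ bounded. Assume that $W(t_0)\ge0$ and that, wherever $W<0$,*
$$
\mathcal P[M_2]-\mathcal P[M_1]\ge2\varepsilon(t)\sup_{y\ge x}W_+(t,y).
$$
*Then $W\ge0$. If $\rho_2$ is nonincreasing, one may take $\varepsilon=0$.*

*Proof.* The total variation of $\rho_2$ is bounded. Hence (2.4) gives $W_t-W_{xx}-bW_x\ge-C\|W_-(t)\|_\infty$ on $\{W<0\}$. Let $w(t)=\sup_{s\le t}\|W_-(s)\|_\infty$. The maximum principle for bounded functions gives $w(t)\le C(t-t_0)w(t)$. Thus $w=0$ on an interval of length $1/(2C)$, and we iterate. ∎

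We will often use the following fact about functions of $x$.

**(T)** *Suppose that $M_1-x_-$ and $M_2-x_-$ are bounded, that $M_2$ is nonincreasing, and that $M_1\le M_2$ on some $[R,\infty)$. Then $M_1(\cdot+L)\le M_2$ for all large $L$.*

Indeed, for $x+L\ge R$ this follows from the monotonicity of $M_2$. For $x+L\le R$, we have $M_1(x+L)\le C-x-L$ and $M_2(x)\ge-x-C$.

## 3. The Traveling Waves

For a wave $\varphi$, set
$$
\psi=K*\varphi,\qquad \Phi(z)=\int_z^\infty\varphi,\qquad m=-\varphi'/\varphi,\qquad \beta=\sigma-2m.
$$
The wave equation is
$$
\varphi''+(\sigma+\chi\psi')\varphi'+g\varphi=0,\qquad g=1+\kappa\psi-(1+\kappa)\varphi. \tag{3.1}
$$
By (2.2), $\sigma\ge2$. Let $\mu_\pm=(\sigma\pm\sqrt{\sigma^2-4})/2$.

A *profile* is a smooth function $\Theta$ such that $\Theta''$ is positive and bounded, $\Theta(+\infty)=0$, and $\theta=-\Theta'$ tends exponentially to $1$ at $-\infty$ and to $0$ at $+\infty$. We write $\mathcal P_\sigma[\Theta]$ for $\mathcal P[\Theta(x-\sigma t)]$.

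**Lemma 3.1 (Shape of the waves).** *For every wave, $\Phi$ is a profile.*

*Proof.* The maximum principle gives $\varphi\le1$. Suppose that $D=\sup_{x\le y}(\varphi(y)-\varphi(x))$ is positive. By the limits of $\varphi$, it is attained at a local minimum $x$ and a local maximum $y$. Then $g(x)\le0\le g(y)$, so
$$
(1+\kappa)D\le\kappa(\psi(y)-\psi(x))\le\kappa D.
$$
This is impossible, hence $\varphi'\le0$. The strong maximum principle for the differentiated equation gives $\varphi'<0$.

Lemma 2.1 gives exponential convergence at $-\infty$. Moreover,
$$
m'=m^2-(\sigma+\chi\psi')m+g, \tag{3.2}
$$
and $g(+\infty)=1$. For large $z$, we thus have $m'\ge\frac12$ whenever $m$ is small. Since $m>0$, it follows that $\liminf_{+\infty}m>0$. ∎

At $+\infty$, (3.1) is therefore an exponentially small perturbation of $y''+\sigma y'+y=0$. By standard asymptotic integration [13, Chapters X–XI], such an equation has a basis of solutions of the form

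- $e^{-\mu_\pm z}(1+O(e^{-\eta z}))$ if $\sigma>2$;
- $e^{-z}(1+O(e^{-\eta z}))$ and $e^{-z}(z+O(e^{-\eta z}))$ if $\sigma=2$.

These expansions can be differentiated. We call the wave *steep* if $\varphi=O(e^{-\mu_+z})$. In all cases, $m$ is bounded and has a limit $\mu\in\{\mu_-,\mu_+\}$ at $+\infty$, and $\min(1,\Phi)\le C\varphi$.

When $\sigma=2$, set $n=1$ if the wave is steep and $n=3$ otherwise. The expansions and (3.2) give, as $z\to+\infty$,
$$
\Phi\sim\varphi\sim cz^{(n-1)/2}e^{-z},\qquad \beta'=O(z^{-2}),\qquad
\beta=\begin{cases}O(e^{-\eta z})&\text{if }n=1,\\ 2/z+O(z^{-2})&\text{if }n=3.\end{cases} \tag{3.3}
$$

We also need a perturbation formula. Let $h>0$ be smooth and nonincreasing, constant on $(-\infty,-1]$, and equal to a finite sum of decaying exponentials on $[0,\infty)$. For a profile $\Theta$ and $|q|\le1$,
$$
\mathcal P_\sigma[\Theta+qh]=\mathcal P_\sigma[\Theta]-q(h''+\sigma h'+h)+O\big(|q|\theta+|q|he^{-\eta z_+}\big). \tag{3.4}
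$$
Indeed, the remainder equals
$$
-\kappa q\theta(K*h-h)+\kappa qh'\big(K*(\Theta+qh)-\Theta-qh\big)+\int_z^\infty(q^2h'^2-2q\theta h').
$$
Here $\eta$ depends only on $d$, $\Theta$ and the slowest exponent in $h$.

**Lemma 3.2 (From supersolutions to waves).** *The set of pairs $(\chi,\sigma)$ admitting a wave is closed. If a profile satisfies $\mathcal P_{\sigma_0}[\Theta]\ge0$ with $\sigma_0\ge2$, then there is a wave of every speed $\sigma\ge\sigma_0$.*

*Proof.* Normalize a sequence of waves by $\varphi(0)=\frac12$. By elliptic estimates, a subsequence converges to a nonincreasing solution of (3.1). Its limits at $\pm\infty$ are zeros of $s(1-s)$, so it is a wave. This proves closedness, and it remains to treat $\sigma>\sigma_0$.

Let $\mu=\mu_-(\sigma)$ and $\mu<\mu'<\min(\mu_+(\sigma),\mu+\eta)$. Take $h=e^{-\mu z}+e^{-\mu'z}$ on $[0,\infty)$. There $-(h''+\sigma h'+h)=ce^{-\mu'z}$, which dominates $he^{-\eta z}$ for large $z$. The other terms in (3.4) are $O(q\theta)$, while $\mathcal P_\sigma[\Theta]\ge(\sigma-\sigma_0)\theta$. So for small $q>0$, $\Theta+qh$ is a profile and $\mathcal P_\sigma[\Theta+qh]\ge0$.

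Let $M$ be the tail mass of the solution with $M(0)=\Theta+qh$. Its density is nonincreasing. The maximum principle preserves exponential convergence at both ends on bounded time intervals, so $M$ is admissible. In the frame $z=x-\sigma t$, Lemma 2.2 gives $M(t)\le M(0)$. A second application shows that $M$ is nonincreasing in $t$. By parabolic estimates, the density converges to a nonincreasing solution of (3.1) that vanishes at $+\infty$.

It remains to show that this limit is nonzero. Convexity gives $K*M\ge M$ and $\int_z^\infty\rho^2\le\rho M$. Hence
$$
M_t\ge M_{zz}+\sigma M_z+(1-\rho)M,\qquad \rho(t,z)\le M(0,z-1)\le Ce^{-\eta z}\quad(z\ge0).
$$
For large $B$, the function $(qe^{-\mu z}-Be^{-\mu'z})_+$ is a subsolution of this linear equation and lies below $M(0)$. It therefore stays below $M$. ∎

**Lemma 3.3 (Sliding).** *Let $M_1,M_2$ be admissible for $t\in\mathbb R$, with uniformly bounded, nonincreasing densities and $\mathcal P[M_1]\le\mathcal P[M_2]$. In the frame $z=x-\sigma t$, suppose that each $M_i$ lies between two fixed translates of a profile, and that*
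$$
\limsup_{z\to+\infty}\ \sup_t\frac{M_1(t,z+a)}{M_2(t,z)}<1\qquad\text{for every }a>0.
$$
*Then $M_1\le M_2$.*

*Proof.* Fix $a>0$ and set $W_s=M_2-M_1(\cdot,\cdot+s)$. There are $R$ and $c$ such that $W_s\ge cM_2$ for $z\ge R$ and all $s\ge a$. As in (T), $W_s\ge0$ everywhere for large $s$. Let $s^*\ge a$ be the smallest such value, and write $W=W_{s^*}$.

For a large fixed $l$ and any $R'$, convexity gives
$$
\rho_2(t,R)\ge\frac{M_2(t,R)-M_2(t,R+l)}{l}\ge c,\qquad \rho_2(t,R')\le M_2(t,R'-1).
$$
Choosing $R'$ large, we obtain $\int_R^{R'}W|\partial_y\rho_2|\ge c$ uniformly in $t$. By (2.4),
$$
W_t-W_{zz}-(\sigma+b)W_z+CW\ge c\quad\text{for }z\le R,\qquad W(t,R)\ge c.
$$
Compare $W$ with $c'(\tau-t+1)$ for $\tau\in[t-1,t]$, with $c'$ small. This gives $W\ge c'$ on $\{z\le R\}$. Since $\rho_1$ is bounded, $s^*$ could be decreased unless $s^*=a$. Finally, let $a\to0$. ∎

**Proposition 3.4 (Classification).** *There is $\sigma^*\in[2,\sqrt{4+\chi}\,]$ such that a wave of speed $\sigma$ exists if and only if $\sigma\ge\sigma^*$. This wave is unique up to translation. Every bounded entire solution that is nonincreasing in $x$, and whose tail mass lies between two translates of $\Phi(x-\sigma t)$, is a translate of this wave.*

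*Proof. Step 1: Existence.* For $\theta=(1+e^{\lambda z})^{-1}$, we have $\theta'=-\lambda\theta(1-\theta)$. Hence
$$
\mathcal P_\sigma[\Theta]=\theta\Big(\sigma-\lambda(1-\theta)-\frac1\lambda-\chi\lambda K*(\theta(1-\theta))\Big)\ge\theta\Big(\sigma-\lambda\Big(1+\frac\chi4\Big)-\frac1\lambda\Big).
$$
The right-hand side vanishes for $\sigma=\sqrt{4+\chi}$ and $\lambda=2/\sigma$. Lemmas 3.1 and 3.2 give the first claim.

*Step 2: Uniqueness.* Label two waves of the same speed so that $\Phi_1/\Phi_2$ has a finite limit at $+\infty$. If the limit were $0$, Lemma 3.3 would place every translate of $\Phi_1$ below $\Phi_2$, which is impossible. After a translation the limit is $1$, and the lemma gives both inequalities.

*Step 3: Entire solutions.* Let $M$ be the tail mass in the moving frame. Take any $t_j$, and let $z_j\to+\infty$. The functions $M(t+t_j,z+z_j)/\Phi(z_j)$ are locally bounded. Since $\int_z^\infty\rho^2\le\rho M$, they solve linear equations whose coefficients tend to those of $G_t=G_{zz}+\sigma G_z+G$.

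For any subsequential limit $G$, the function $w=e^{\mu z}G$ is a bounded positive entire solution of $w_t=w_{zz}+(\sigma-2\mu)w_z$. It is therefore constant. Consequently, for every $\tau$ and $a$,
$$
M(t+\tau,z+a)/M(t,z)\to e^{-\mu a}\quad\text{as }z\to+\infty,\ \text{uniformly in }t.
$$
Lemma 3.3 gives $M(\cdot+\tau,\cdot)\le M$ for every $\tau\in\mathbb R$. Thus $M$ is stationary, and Step 2 applies. ∎

## 4. Inside Dynamics and the Pulled-to-Pushed Transition

### 4.1. Deformations of a Wave

Consider a labelled subpopulation $\nu\varphi$ that has the same drift and growth rate as the wave. As in [7, 9], its neutral fraction solves
$$
\nu_t=\nu_{zz}+V'\nu_z,\qquad e^V=\varphi^2e^{\sigma z+\chi\psi},\qquad V'=\beta+\chi\psi'.
$$
Displacements of the tail mass are governed by the same operator, with two additional terms:
$$
\mathcal AN=N_{zz}+V'N_z+\kappa\int K(z-y)\varphi(y)\big(N(y)-N(z)\big)dy+\frac1{\varphi(z)}\int_z^\infty\varphi^2N_y\,dy.
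$$
If $N=0$ for $z\le0$ and $|N_z|\le\varepsilon(1+z_+)$, the exponential decay of $\varphi$ and $K$ gives
$$
\mathcal AN=N_{zz}+\beta N_z+O(\varepsilon e^{-\eta z_+}). \tag{4.1}
$$

**Lemma 4.1 (Deformation).** *Let $N(t,z)$ be smooth and vanish for $z\le0$. Suppose that $N_z\ge-\frac12$ and $|N_z|\le\varepsilon(1+z_+)$, where $\varepsilon=\varepsilon(t)\le1$. Set $z=x-Y(t)$, $\xi=z+N$ and $M=\Phi(\xi)$. Then*
$$
\frac{\mathcal P[M]}{\varphi(\xi)}=(\dot Y-\sigma)(1+N_z)-N_t+\mathcal AN+(\beta(\xi)-\beta(z))N_z-m(\xi)N_z^2+O(\varepsilon^2e^{-\eta z_+}). \tag{4.2}
$$
*If $\|N_{zz}\|_\infty$ is small enough, then $M_{xx}>0$.*

*Proof.* The density is $\varphi(\xi)(1+N_z)$, and
$$
M_{xx}=\varphi(\xi)\big(m(\xi)(1+N_z)^2-N_{zz}\big).
$$
Since $\inf_{[0,\infty)}m>0$, the last claim follows.

Subtracting the identity $\mathcal P_\sigma[\Phi](\xi)=0$, we find
$$
\frac{\mathcal P[M]}{\varphi(\xi)}=(\dot Y-\sigma)(1+N_z)-N_t+N_{zz}+\beta(\xi)N_z-m(\xi)N_z^2+I+J,
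$$
where
$$
I=\chi\psi'(\xi)N_z+\kappa(1+N_z)\int K(z-y)\big[\Phi(y+N(z))-\Phi(y+N(y))\big]dy,
$$
$$
J=\int_z^\infty\frac{\varphi(\xi(y))^2}{\varphi(\xi(z))}(1+N_y)N_y\,dy.
$$
The part of $I+J$ that is linear in $N$ equals $\mathcal AN-N_{zz}-\beta(z)N_z$. We bound the rest by Taylor's formula, using $|N|\le\varepsilon(1+z_+)^2$ and $N\ge-z_+/2$.

In $I$, for $z\ge0$, the points $y$, $y+N(y)$ and $y+N(z)$ are at least $z/2-|y-z|$. Moreover, $|\varphi'(s)|+|\psi''(s)|\le Ce^{-\eta s_+}$, with $\eta<d^{-1/2}$. In $J$, the gradient of $(s,s')\mapsto\varphi(s')^2/\varphi(s)$ is $O(\varphi(s'))$ on the convex set $\{s\le s'\}$. Both remainders are thus bounded by $\varepsilon^2$ times a polynomial in $z_+$ times $e^{-\eta z_+/2}$. ∎

**Lemma 4.2 (Corrector).** *Let $\omega=(1+z_+)^{-k}$, and assume one of the following:*

1. *$\sigma>2$, the wave is not steep, and $k=0$;*
2. *$\sigma=2$, $n=3$, and $k\in\{1,2\}$;*
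3. *$\sigma=2$, $n=1$, and $k=2$.*

*There is a smooth nondecreasing $H$, vanishing for $z\le0$, with $H'$ and $H''$ bounded and $\mathcal AH\ge c\,\omega$ on $\mathbb R$. In case 2, $H'=O(z^{1-k})$ at $+\infty$.*

*Proof.* Solve the linear equation
$$
(e^VH')'=e^V(\zeta\omega+\kappa\psi H),\qquad H=0\ \text{ on }(-\infty,0].
$$
Its integral form shows that $H,H'>0$ on $(0,\infty)$. Hence
$$
\mathcal AH\ge\zeta\omega+\varphi^{-1}\int_z^\infty\varphi^2H'\ge c\,\omega,
$$
where the integral provides the lower bound for $z\le1$.

On $[0,\infty)$, $e^V$ is comparable to $e^{(\mu_+-\mu_-)z}$, $(1+z)^2$ and $1$ in the three cases. In particular, $H'(z)\le C\int_0^z(1+\psi H)$. Since $\int_0^\infty z\psi<\infty$, Grönwall's lemma gives $H'\le C(1+z)$. Thus $\psi H\le C\omega$ and
$$
H'(z)\le Ce^{-V(z)}\int_0^ze^V\omega .
$$
This gives the bounds on $H'$, and the equation then bounds $H''$. ∎

### 4.2. The Critical Strength

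**Theorem 4.3.** *There is $\chi^*>0$, with $2-\frac d2\le\chi^*\le32+8\sqrt d$, such that:*

- *if $\chi<\chi^*$, then $\sigma^*=2$ and $n=3$;*
- *if $\chi=\chi^*$, then $\sigma^*=2$ and $n=1$;*
- *if $\chi>\chi^*$, then $\sigma^*>2$ and the minimal wave is steep.*

*Proof. Step 1: Definition of $\chi^*$.* A profile satisfies $K*\Theta>\Theta$, so $\mathcal P_\sigma[\Theta]$ is strictly decreasing in $\chi$. By Lemma 3.2 and Proposition 3.4, the set $\{\chi\ge0:\sigma^*=2\}$ is a closed interval containing $0$. Let $\chi^*$ be its supremum.

Every wave satisfies $\varphi'+\sigma\varphi+\chi\varphi\psi'=\int_z^\infty\varphi(1-\varphi)$. Hence $\chi|\psi'|\le\sigma$ and $\int\varphi(1-\varphi)=\sigma$. With $\varphi(0)=\frac12$, these two facts give
$$
\frac\chi{4\sigma}\le\int|\psi-\mathbf 1_{z<0}|\le\int|\varphi-\mathbf 1_{z<0}|+\sqrt d\le2\sigma+\sqrt d.
$$
Taking $\sigma=2$ proves the upper bound on $\chi^*$.

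*Step 2: The case $\chi>\chi^*$.* Suppose that the minimal wave is not steep. Take $H$ from case 1 of Lemma 4.2. For small $\varepsilon$, $\Theta=\Phi(z+\varepsilon H)$ is a profile. Since $\beta$ has a limit at $+\infty$, we have $\beta(z+\varepsilon H)-\beta(z)\to0$ uniformly as $\varepsilon\to0$. For $\sigma<\sigma^*$, (4.2) gives
$$
\mathcal P_\sigma[\Theta]/\varphi(\xi)\ge-2(\sigma^*-\sigma)+c\varepsilon-o(\varepsilon).
$$
This is positive for small $\varepsilon$ and $\sigma$ close to $\sigma^*$. Lemma 3.2 then contradicts minimality.

*Step 3: The case $\chi=\chi^*$.* Suppose that $n=3$. Use the same deformation, with $H$ from case 2 and $k=2$. Then $H'=O(1/z)$ and $H=O(\log z)$. By (3.3) and (4.2),
$$
\mathcal P_2[\Theta]/\varphi(\xi)\ge(c\varepsilon-C\varepsilon^2)\,\omega.
$$
Fix a small $\varepsilon$. Since $K*\Theta-\Theta\le C\omega$, the inequality $\mathcal P_2[\Theta]\ge0$ persists for slightly larger $\chi$. This contradicts the definition of $\chi^*$, so $n=1$.

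Now multiply the wave equation by $e^z$ and integrate. The boundary terms vanish because $n=1$. With $w=e^{z/2}\varphi$, we get
$$
\int w^2=-\chi^*\int e^z\varphi\psi'.
$$
Thus $\chi^*>0$. For $d<4$, symmetrization turns the right-hand side into $\chi^*\iint Q(z-y)w(z)w(y)$, with $Q(s)=-K'(s)\sinh(s/2)$. Since $\|Q\|_1=2/(4-d)$, Young's inequality gives $\chi^*\ge2-d/2$.

*Step 4: The case $\chi<\chi^*$.* Let $\Phi_1$ and $\Phi_2$ be the tail masses of the waves of speed $2$ for $\chi$ and $\chi^*$. At the parameter $\chi$, we have $\mathcal P_2[\Phi_2]>0$. Suppose that the first wave is steep, and translate it so that $\Phi_1/\Phi_2\to1$.

By Lemma 3.3, $W=\Phi_2-\Phi_1\ge0$. Also $W=o(e^{-z})$. By (2.4),
$$
W''+(2+b)W'+\big(1-(\kappa+2)\varphi_2\big)W<0,\qquad b=O(e^{-\eta z}).
$$
Let $y\sim e^{-z}$ solve the corresponding equation, and set $a=y^2\exp\int_0^z(2+b)$. Then $a$ has a positive limit, and $(a(W/y)')'<0$ for large $z$. So $W/y$ is a nonnegative, strictly concave function of $\int dz/a$ on a half-line. It cannot tend to $0$, a contradiction. ∎

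## 5. Asymptotic Spreading Properties

From now on, $\rho$ solves (1.1)–(1.2), $\sigma=\sigma^*$ and $\varphi=\varphi^*$.

### 5.1. The Density Becomes Monotone

Regard (2.1) as a local linear equation with bounded coefficients. For large $C$, the function $e^{Ct-x^2/(8(t+1))}$ is a supersolution on $x\ge0$. The function $e^{-Ct-x^2/(2(t-1))}$ is a subsolution on $x\ge1$, $t>1$. Comparison on these half-lines gives
$$
c_te^{-x^2/(2(t-1))}\le\rho(t,x)\le Ce^{Ct-x^2/(8(t+1))}\qquad(t>1,\ x\ge1). \tag{5.1}
$$
By (2.2), Lemma 2.1 and interpolation with the bounded higher derivatives,
$$
|\rho-1|+|\rho_x|+|\rho_{xx}|+|\rho_t|+|S_x|\le Ce^{-\gamma t}\qquad(t\ge1,\ |x|\le1+t/3). \tag{5.2}
$$

**Proposition 5.1 (Decay of the upward variation).** *We have*
$$
\int_1^\infty\!\!\int_0^\infty(\rho_x)_+\,dx\,dt<\infty,\qquad\text{and}\qquad \rho(t,y)\le C\rho(t,x)\quad(t\ge1,\ 0\le x\le y). \tag{5.3}
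$$

*Proof. Step 1: The far tail is decreasing.* The function $w=e^{\chi S/2}\rho$ solves $w_t=w_{xx}+\Pi w$, where
$$
\Pi=\tfrac\chi2(S_t+S_{xx})-\tfrac{\chi^2}4S_x^2+1-\rho,\qquad S_t=S_{xx}+\chi K'*(\rho S_x)+K*(\rho-\rho^2).
$$
Thus $\Pi$ is bounded and $\|\Pi_x(t)\|_\infty\le C(1+t^{-1/2})$. Let $\mathsf b$ be a Brownian bridge on $[0,t]$ for the generator $\partial_{xx}$. The Feynman–Kac formula reads
$$
w(t,x)=\int_{-\infty}^{x_{\rm in}}\frac{e^{-(x-y)^2/4t}}{\sqrt{4\pi t}}\,w(0,y)\ \mathbb E\exp\Big(\int_0^t\Pi\big(s,y+\tfrac st(x-y)+\mathsf b_s\big)ds\Big)dy.
$$
The logarithm of the expectation is $C(1+t)$-Lipschitz in $x$. Hence $p=\rho_x/\rho$ satisfies
$$
p\le-\frac{x-x_{\rm in}}{2t}+C(1+t).
$$
In particular, $p_+$ vanishes for large $x$, locally uniformly in $t\ge1$.

*Step 2: A Lyapunov functional.* Divide (2.1) by $\rho$ and differentiate:
$$
p_t=(p_x+p^2+\chi S_xp)_x+\kappa S_x-(1+\kappa)\rho_x.
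$$
Multiply by a smooth nondecreasing approximation of $\mathbf 1_{p>0}$, integrate over $x>0$, and pass to the limit. The boundary term is controlled by (5.2), so
$$
\frac d{dt}\int_0^\infty p_+\le\kappa\int_0^\infty(S_x)_+-(1+\kappa)\int_0^\infty(\rho_x)_++Ce^{-\gamma t}.
$$
Since $(S_x)_+\le K*(\rho_x)_+$, (5.2) also gives $\int_0^\infty(S_x)_+\le\int_0^\infty(\rho_x)_++Ce^{-\gamma t}$. Therefore
$$
\frac d{dt}\int_0^\infty p_++\int_0^\infty(\rho_x)_+\le Ce^{-\gamma t}.
$$
Integration in time proves both claims. ∎

### 5.2. Trapping the Solution

We discard the left part of the solution by setting
$$
\tilde\rho=1+\zeta(x+1)(\rho-1),\qquad M(t,x)=\int_x^\infty\tilde\rho(t,y)\,dy.
$$
For $t\ge1$, $M$ is admissible, positive and decreasing. We claim that
$$
|\mathcal P[M]|\le Ce^{-\gamma t}\tilde\rho. \tag{5.4}
$$
For $x\ge0$, we have $\mathcal P[M]=\chi\rho\,K'*(\tilde\rho-\rho)$, and (5.2) applies. For $x\le0$,
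$$
\mathcal P[M](x)-\mathcal P[M](0)=\int_x^0\big(\tilde\rho_t-\tilde\rho(1-\tilde\rho)\big)+\big[\tilde\rho_x+\chi\tilde\rho\,K'*\tilde\rho\big]_0^x=O(e^{-\gamma t}),
$$
and $\tilde\rho\ge c$ there. This proves (5.4).

With the constants of (5.4), set $\varepsilon(t)=Ce^{-\gamma t}+\int(\tilde\rho_x)_+dx$. This function is continuous, and it is integrable on $[1,\infty)$ by Proposition 5.1.

**Lemma 5.2 (Trapping).** *Let $t_0\ge1$ and $\Lambda\ge1$. Let $M^\pm$ be admissible on $[t_0,\infty)$, with densities $\rho^\pm$. Assume that:*

*(a) $\rho^+$ is nonnegative and nonincreasing, and $\mathcal P[M^+]\ge0$;*

*(b) wherever $M^->0$, we have $\mathcal P[M^-]\le0$ and $\min\{1,\sup_{y\ge x}|M^-(t,y)|\}\le\Lambda\rho^-(t,x)$;*

*(c) $|\rho^-|\le\Lambda$ and $M^+-M^-\le\Lambda$.*

*If $M^-\le M\le M^+$ at time $t_0$, then for all $t\ge t_0$,*
$$
M(t,x+\Delta)\le M^+(t,x),\qquad M(t,x-\Delta)\ge M^-(t,x),\qquad \Delta=\exp\Big(6\Lambda^2\int_{t_0}^\infty\varepsilon\Big)-1.
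$$
*In particular, $\Delta\to0$ as $t_0\to\infty$ with $\Lambda$ fixed.*

*Proof.* Define $a$ and $s$ by
$$
\dot a=\varepsilon,\qquad \dot s=4\Lambda^2\varepsilon\,(1+2a+s),\qquad a(t_0)=s(t_0)=0.
$$
Then $2a+s\le\Delta$. By (5.4), $M(t,x+a)$ is a subsolution. Lemma 2.2 places it below $M^+$.

Next, let $M_2=M(t,x-a)$, $M_1=M^-(t,x+s)$ and $W=M_2-M_1$. The upper bound and (c) give $W\le\Lambda(1+2a+s)$. At a point where $W<0$, we have $M_1>M_2>0$. As $M_2$ decreases, $\sup_{y\ge x}W_+\le2\sup_{y\ge x}|M_1|$ there. By (b) and (5.4),
$$
2\varepsilon\sup_{y\ge x}W_+\le4\Lambda^2\varepsilon\,(1+2a+s)\rho_1=\dot s\rho_1\le\mathcal P[M_2]-\mathcal P[M_1].
$$
Lemma 2.2 gives $W\ge0$. ∎

**Lemma 5.3 (From the tail mass to the density).** *Suppose that, for some $L$ and every $z$, all limit points of $M(t,X(t)+z)$ as $t\to\infty$ lie in $[\Phi(z+L),\Phi(z-L)]$. Then, for large $t$,*
$$
|\tilde\rho(t,X(t)+z)-1|\le Ce^{\gamma z}\qquad(z\le0). \tag{5.5}
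$$
*If $M(t,X(t)+z)\to\Phi(z-x_\infty)$ for every $z$, then (1.3) and (1.4) hold.*

*Proof.* For a large fixed $R$ and large $t$, the mass in $[X,X+R]$ is bounded below. By (5.3) and (2.2), $\rho\ge c$ on $[-t,X(t)]$. For $-X-1\le z\le0$, Lemma 2.1 with radius $|z|/(4\sigma)$ gives (5.5). Further to the left, $\tilde\rho=1$.

Under the second assumption, the bounds on derivatives give $\rho(t,X+\cdot)\to\varphi(\cdot-x_\infty)$ in $C^2_{\rm loc}$. Estimates (5.5) and (5.3) control the two tails, and (1.3) follows. Since $\varphi'<0$, the point $\bar x(t)$ is unique and differentiable for large $t$. By the equation, $\dot{\bar x}=-\rho_t/\rho_x\to\sigma$. ∎

It remains to prove the convergence of $M(t,X(t)+z)$.

### 5.3. Convergence above the Critical Strength

Let $\chi>\chi^*$. By Theorem 4.3, $\Phi\sim\varphi/\mu_+\sim ce^{-\mu_+z}$, with $\mu_+>1$.

*Step 1: Barriers.* In (3.4), take $h=e^{-z}$ on $[0,\infty)$. With $\gamma_0=(\sigma-2)/2$, we obtain
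$$
\pm\mathcal P_\sigma[\Phi\pm qh]\ge q(\gamma_0h-C\varphi)\qquad(0\le q\le1).
$$
Set $q(t)=q_0e^{-\gamma_0(t-t_0)}$ and
$$
M^\pm=(\Phi\pm qh)\big(x-\sigma t-x_0\mp B(q_0-q)\big).
$$
Then $\pm\mathcal P[M^\pm]\ge q(B\gamma_0\rho^\pm-C\varphi)$.

For small $q_0$, the density $\rho^+\ge\varphi$ is nonincreasing. Where $M^->0$, we have $\rho^-\ge c\varphi$. For large $z$, this follows from $\rho^-=\varphi-qh>\varphi-\Phi$. On the remaining half-line, it follows from the smallness of $q_0$. At such points we also have $\sup_{y\ge x}|M^-|\le\Phi$. Thus (a)–(c) hold, with $B$ and $\Lambda$ independent of $t_0$, $x_0$ and small $q_0$.

*Step 2: Convergence along a sequence.* Take $t_0=2$. Use $M^+$ with $q_0=0$, and $M^-$ with a small $q_0>0$. The latter is negative for large $x$. By (5.1) and (T), translates of these barriers enclose $M(t_0)$. Lemma 5.2, with a larger $\Lambda$, gives
$$
\Phi(z+L)-o(1)\le M(t,\sigma t+z)\le\Phi(z-L).
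$$
Along some $t_j\to\infty$, the functions $\rho(t+t_j,x+\sigma t_j)$ converge locally smoothly to an entire solution. It is nonincreasing by (5.3). The upper bound ensures that the tail masses converge as well. By Proposition 3.4, the limit is $\varphi(x-\sigma t-x_\infty)$ for some $x_\infty$.

*Step 3: Full convergence.* Fix a small $q_0>0$. For large $j$,
$$
|M(t_j,\sigma t_j+x_\infty+z)-\Phi(z)|\le q_0h(z)\qquad\text{for all }z.
$$
This uses local convergence, (5.5) on the left, and $\Phi=o(h)$ on the right. Apply Lemma 5.2 with $t_0=t_j$ and $x_0=x_\infty$. All limit points of $M(t,\sigma t+x_\infty+z)$ then lie between $\Phi(z+Bq_0+\Delta)$ and $\Phi(z-Bq_0-\Delta)$. Let $j\to\infty$, and then $q_0\to0$. Lemma 5.3 proves the Main Theorem for $\chi>\chi^*$.

### 5.4. Convergence at and below the Critical Strength

Let $\chi\le\chi^*$, so that $\sigma=2$ and $r=n/2$. Take $H$ and $\omega$ from Lemma 4.2, with $k=1$ if $n=3$ and $k=2$ if $n=1$. By (3.3), $\beta=(n-1)/z+O(\omega/z)$ for $z\ge1$.

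Let $\ell_0$ be smooth on $[0,\infty)$, and constant near $0$ and near $\infty$. Let $Z$ be a standard Gaussian vector in $\mathbb R^n$, and let $e_1$ be a unit vector. For $t\ge T\ge1$ and $z\ge0$, define
$$
e^{-\ell(t,z)}=\mathbb E\exp\Big(-\ell_0\Big(\Big|\tfrac{\sqrt T}{t}ze_1+\sqrt{2(1-T/t)}\,Z\Big|\Big)\Big),\qquad F=r\log t+\frac{z^2}{4t}+\ell.
$$
Then $\ell(T,z)=\ell_0(z/\sqrt T)$. Completing the square in the heat kernel shows that $e^{-F}$ is a radial solution of the heat equation in $\mathbb R^n$, that is,
$$
F_t=F_{zz}+\frac{n-1}zF_z-F_z^2. \tag{5.6}
$$
Differentiating under the expectation gives, with constants independent of $T$,
$$
|\ell|\le C,\qquad|\ell_z|\le Ct^{-1/2},\qquad|F_{zz}|\le C/t,\qquad|F_z|\le Cz/t. \tag{5.7}
$$
The last bound uses $F_z(t,0)=0$. By (5.6), $F_t=O(1/t)$ for $z\le1$.

For $\lambda\in\{1,3\}$, set
$$
N^\pm=\zeta(z)\big(F(t,z)-F(t,0)\mp\lambda z^2t^{-3/2}\big)\pm\frac{AH(z)}t,\qquad Y^\pm=2t-F(t,0)\mp Bt^{-1/2},
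$$
and let $M^\pm=\Phi(z+N^\pm)$, where $z=x-Y^\pm(t)$.

**Lemma 5.4 (Diffusive barriers).** *There are $A,B,\Lambda,T_0$, depending on $\ell_0$, such that for every $T\ge T_0$ the functions $M^\pm$ satisfy (a)–(c) of Lemma 5.2 on $[T,\infty)$.*

*Proof.* For fixed $A$ and large $T$, (5.7) gives
$$
N_z^\pm\ge-Ct^{-1/2},\qquad|N^\pm_z|\le C(1+z_+)/t,\qquad|N^\pm_{zz}|\le C/t.
$$
Hence Lemma 4.1 applies with $\varepsilon=C/t$, and $M^\pm$ are admissible and convex. Since $\xi\ge z/2$ for $z\ge0$, the densities are uniformly bounded. They are at least $\varphi(\xi)/2$, and $Y^+-Y^-$ is bounded. This proves everything except the signs of $\mathcal P[M^\pm]$.

Let $z\ge1$. Below, $O_0$ denotes a bound independent of $A$, and no implied constant depends on $B$ or $T$. By (3.3), (4.1) and (5.7), the terms of (4.2) are
$$
\begin{aligned}
(\dot Y-2)(1+N_z)&=-F_t(t,0)\pm\tfrac B2t^{-3/2}(1+N_z)+O(zt^{-2}),\\
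-N_t&=-F_t+F_t(t,0)\mp\tfrac32\lambda z^2t^{-5/2}+O(zt^{-2}),\\
\mathcal AN&=F_{zz}+\tfrac{n-1}zF_z\pm\tfrac At\mathcal AH+O_0(\omega/t)+O(t^{-3/2}),\\
(\beta(\xi)-\beta(z))N_z&=O(zt^{-2}),\\
-m(\xi)N_z^2&=-F_z^2\pm2\lambda z^2t^{-5/2}+O(zt^{-2}+z^2t^{-3}).
\end{aligned}
$$
The fourth line uses $\beta'=O(z^{-2})$ and $N=O(z^2/t)$. The fifth uses $m(\xi)=1+O(1/z)$ and $F_z=z/(2t)+O(t^{-1/2})$.

The terms containing $F$ cancel by (5.6). We obtain
$$
\pm\frac{\mathcal P[M^\pm]}{\varphi(\xi)}\ge(cA-C_0)\frac\omega t+\frac B4t^{-3/2}+\frac\lambda2z_+^2t^{-5/2}-C\big(t^{-3/2}+z_+t^{-2}+z_+^2t^{-3}\big),
$$
with $C_0$ independent of $A$. This also holds for $z\le1$. There $\omega\ge\frac14$, and all terms other than those in $\mathcal AH$ and $B$ are $O_0(1/t)+O(t^{-2})$.

Choose $A=C_0/c$. By Young's inequality, $Cz_+t^{-2}\le\frac14z_+^2t^{-5/2}+C^2t^{-3/2}$. The right-hand side is therefore nonnegative once $B$ and $T_0$ are large. ∎

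*Proof of the Main Theorem for $\chi\le\chi^*$.* Since $\Phi$ is a decreasing bijection from $\mathbb R$ onto $(0,\infty)$, we can define the *phase* $\alpha$ of $M$ by
$$
M(t,X(t)+z)=\Phi\Big(z+\frac{z_+^2}{4t}+\alpha(t,z)\Big).
$$

*Step 1: A bound on the phase.* Use Lemma 5.4 with $\ell_0=0$ and $\lambda=1$. Fix $T\ge T_0$, and set $t_0=3T+1$ and $T'=3(t_0+1)$. By (5.1) and (3.3), for large $x$,
$$
M^-(T,x)\le e^{-x^2/(5T)}\le M(t_0,x)\le e^{-x^2/(3T')}\le M^+(T',x).
$$
By (T), Lemma 5.2 applies to suitable spatial translates of $M^-(t-t_0+T,\cdot)$ and $M^+(t-t_0+T',\cdot)$.

The bounded shifts in space and time, the cutoff and the corrector change the phase by $O(1+z_+/t+z_+^2/t^2)$. For large $t$, this is at most $C+z_+^2t^{-3/2}$. Hence, for some $L$ and all large $t$,
$$
|\alpha(t,z)|\le L+2z_+^2t^{-3/2}\qquad(z\in\mathbb R). \tag{5.8}
$$

*Step 2: Compactness on the diffusive scale.* Let $t\in[T/2,T]$ and $x=2t-r\log T+z$, with $z/\sqrt T$ in a compact subset of $(0,\infty)$. By (5.8) and (3.3), the function $w=T^{-(n-1)/4}e^zM$ is bounded above and below by positive constants, uniformly for large $T$.

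By (5.3) and (5.8), in this region,
$$
\sup_{y\ge x}\rho(t,y)\le CM(t,x-1)\le CM(t,x),\qquad M+K*M\le Ce^{-c\sqrt T}.
$$
So (2.3) and (5.4) give $w_t-w_{zz}=O(e^{-c\sqrt T})$. Interior estimates in the variables $(t/T,z/\sqrt T)$ show that the functions $y\mapsto w(T,\sqrt Ty)$ are locally equicontinuous. Moreover,
$$
w(T,\sqrt Ty)=(c+o(1))\,y^{(n-1)/2}\exp\big(-y^2/4-\alpha(T,\sqrt Ty)\big).
$$
Hence, along some $T_j\to\infty$, $\alpha(T_j,\sqrt{T_j}\,\cdot)$ converges locally uniformly on $(0,\infty)$ to a continuous function $\alpha_\infty$, with $|\alpha_\infty|\le L$. Define
$$
x_\infty=\log\mathbb E\exp\big(-\alpha_\infty(\sqrt2|Z|)\big).
$$

*Step 3: Convergence.* Fix $\delta>0$. By dominated convergence, we can choose smooth functions $\ell_0^+<\alpha_\infty<\ell_0^-$ with two properties. First, $\ell_0^\pm=\mp(L+1)$ outside a compact interval $E\subset(0,\infty)$. Second, the numbers
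$$
x^\pm=\log\mathbb E\exp\big(-\ell_0^\pm(\sqrt2|Z|)\big)
$$
satisfy $|x^\pm-x_\infty|\le\delta$.

Let $M^+$ be the upper barrier built from $\ell_0^+$, and $M^-$ the lower barrier built from $\ell_0^-$, both with $\lambda=3$ and $T=T_j$. Since $Y^\pm-X$ are uniformly bounded, this pair satisfies (a)–(c) with $\Lambda$ independent of $j$. At time $T$, their phases are
$$
\ell_0^\pm(z_+/\sqrt T)\mp3z_+^2T^{-3/2}+O(T^{-1/2}+z_+/T).
$$
The last term is at most $z_+^2T^{-3/2}+CT^{-1/2}$ in absolute value. It follows that $M^-\le M\le M^+$ at time $T_j$ for large $j$. For $z/\sqrt T\in E$ this is a consequence of Step 2, and elsewhere it is a consequence of (5.8).

As $t\to\infty$ with $T$ fixed, $\ell^\pm(t,0)\to-x^\pm$ and $N^\pm\to0$ locally uniformly. Thus $M^\pm(t,X(t)+z)\to\Phi(z-x^\pm)$. Lemma 5.2 gives
$$
\Phi(z-x^-+\Delta)\le\liminf_{t\to\infty}M(t,X(t)+z)\le\limsup_{t\to\infty}M(t,X(t)+z)\le\Phi(z-x^+-\Delta).
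$$
Let $j\to\infty$, so that $\Delta\to0$, and then let $\delta\to0$. We obtain $M(t,X(t)+z)\to\Phi(z-x_\infty)$ for every $z$. Lemma 5.3 completes the proof. ∎
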